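\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\qbinom}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Pf}{Pf}

\title{A proof by hand of the $q$-TSPP theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The product formula of Andrews and Robbins for totally symmetric plane
partitions, counted by orbits, was proved by Koutschan, Kauers and Zeilberger
with computer-generated certificates of several gigabytes. We give a short
elementary proof that needs no computer.
\end{abstract}

\noindent\emph{Keywords:} enumerative combinatorics $|$ plane partitions $|$
Pfaffians $|$ $q$-difference operators

\section{Proemium}

In the 1980s Richard Stanley collected a list of conjectured product formulas
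for symmetry classes of plane partitions~\cite{Sta1,Sta2}. The last of them to
be settled was the one that George Andrews and David Robbins had found,
independently, around 1983. It is also the one for which, as far as we know, no
proof has been available that a reader could check without a machine
(see~\cite{Kra2} for the history). The purpose of this article is to supply one.

We regard a plane partition as a finite set $\pi$ of triples of positive
integers which is closed under decreasing any coordinate. It is \emph{totally
symmetric}, a TSPP for short, if it is also closed under permuting the
coordinates. The group $S_3$ then acts on $\pi$, and we write $\pi/S_3$ for the
set of orbits. Let $T(n)$ be the set of TSPPs contained in $\{1,\dots,n\}^3$.

Soichi Okada~\cite{O} expressed the orbit-counting generating function of $T(n)$
as a Pfaffian, and its square as a determinant. John Stembridge~\cite{Ste2}
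settled the case $q=1$ by relating it to the enumeration of cyclically symmetric
plane partitions, and computer-assisted proofs of that case followed
in~\cite{APS,Kou}. For general $q$, Christoph Koutschan, Manuel Kauers and Doron
Zeilberger~\cite{KKZ} evaluated Okada's determinant. They guessed about 30
megabytes of recurrences for its normalized cofactors and verified the necessary
identities with certificates of up to 7 gigabytes. Their result is the following.

\begin{thm}\label{main}
For every $n\ge0$,
\[
  Z_n:=\sum_{\pi\in T(n)}q^{|\pi/S_3|}
  =\prod_{1\le i\le j\le k\le n}\frac{1-q^{i+j+k-1}}{1-q^{i+j+k-2}}.
\]
\end{thm}

\noindent\emph{Plan of the proof.}
Section~\ref{sec:raft} turns Okada's Pfaffian into a linear system for a
polynomial $P$ of degree~$N$. The first equation that $P$ fails to satisfy is
missed by a known multiple of $Z_{N+1}/Z_{N-1}$. Section~\ref{sec:tri} solves a
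different linear system, which involves a cube root of unity, by rotating a
triangular array. Its solutions $\chi_0,\chi_1,\dots$ are explicit.
Section~\ref{sec:bow} gives a $q$-difference operator of order two that maps $P$
to a combination of $\chi_N$ and $\chi_{N-1}$. Comparing one coefficient then
determines $Z_{N+1}/Z_{N-1}$. We never need a formula for $P$.
\medskip

Apart from standard facts about Pfaffians and $q$-binomial coefficients, we quote
only two general results: the Lindstr\"om--Gessel--Viennot lemma and Okada's
formula for the sum of the maximal minors of an arbitrary matrix. Nothing
from~\cite{KKZ} is assumed.

Several of the ideas have a history. The reduction in Section~\ref{sec:raft} is
in substance Okada's. Reading off a quotient of determinants from a vector of
cofactors is the starting point of~\cite{Zei,KKZ}, and its Pfaffian form appears
in~\cite{IK}. The passage from total to cyclic symmetry follows Stembridge's
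strategy for $q=1$. Explicit solutions of linear systems with a threefold
symmetry go back to the proof of the Macdonald conjecture by Mills, Robbins and
Rumsey~\cite{MRR}, and our triangular arrays were suggested by Kuperberg's
description of the Kasteleyn matrix of a hexagon in terms of
$\mathfrak{sl}_2$~\cite{Kup}. The main new ingredient is the operator
identity~\eqref{key}, which makes the passage possible for general~$q$.

\section{The Raft}\label{sec:raft}

We first fix notation and then reduce the enumeration to a linear system.
Throughout, $q$ is an indeterminate, $(a)_n=(1-a)(1-aq)\cdots(1-aq^{n-1})$, and
$\qbinom nk=(q)_n/((q)_k(q)_{n-k})$ for $0\le k\le n$, with value $0$ for other~$k$.
We use the two Pascal rules and the $q$-Vandermonde sum (see~\cite{GR}):
\[
  \qbinom{n+1}k=\qbinom n{k-1}+q^k\qbinom nk
  =q^{n+1-k}\qbinom n{k-1}+\qbinom nk,
  \qquad
  \sum_k q^{k^2}\qbinom mk\qbinom nk=\qbinom{m+n}m.
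\]

On polynomials in $x$ define
\[
  \sigma f(x)=f(x/q),\qquad \nabla f(x)=\frac{f(x)-f(x/q)}x.
\]
Then $\nabla x^k=(1-q^{-k})x^{k-1}$ and $\nabla\sigma=q^{-1}\sigma\nabla$. On
sequences $s=(s_b)_{b\ge0}$ define
\[
  (Ss)_b=s_{b+1},\qquad (Ds)_b=q^{-b}(s_b-s_{b+1}),
  \qquad\text{so that}\quad SD=q^{-1}DS.
\]
A polynomial $f$ has a sequence of \emph{values} $Vf$ and a sequence of
\emph{Newton coefficients} $Cf$:
\[
  (Vf)_b=f(q^b),\qquad (Cf)_b=(\nabla^bf)(1).
\]
The polynomials $\nu_a(x)=q^a(x)_a/(q)_a$ satisfy $\nabla\nu_a=\nu_{a-1}$ for
$a\ge1$, and $\nu_a(1)=\delta_{a,0}$. Hence $f=\sum_a(Cf)_a\nu_a$. We also note that
$\nu_a(q^{i+1})=q^a\qbinom{a+i}i$ for $i\ge0$.

\begin{lem}\label{lem:P}
For every $N\ge1$ there are a polynomial $P$ and a sequence $s$, both over
$\Q(q)$, such that $\nabla^NP=1$ and $CP=(1+S)s$, and such that the sequence
$e=VP+(1+D)s$ satisfies
\[
  e_0=e_1=\dots=e_N=0,\qquad e_{N+1}=q^{-N-1}\,\frac{Z_{N+1}}{Z_{N-1}}.
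\]
\end{lem}

\begin{proof}
\emph{Step 1: a sum of minors.}
Representing each orbit by its sorted triple identifies $T(n)$ with the set of
order ideals in $\{(a,b,c):1\le a\le b\le c\le n\}$. Given such an ideal, let
$\lambda^{(a)}_k$ be the number of its triples of the form $(a,a+k-1,c)$. The
conditions on the ideal say exactly that every $\lambda^{(a)}$ is a partition into
distinct parts, that $\lambda^{(1)}_1\le n$, and that
\begin{equation}\label{nest}
  \lambda^{(a+1)}_k\le\lambda^{(a)}_{k+1}\qquad(a,k\ge1).
\end{equation}
The number of orbits is $\sum_a|\lambda^{(a)}|$.

A partition $\lambda$ into $j\ge1$ distinct parts, the largest being $i$, is
encoded by the path through the points $(h,\#\{k:\lambda_k\ge h\})$ for
$h=i,i-1,\dots,1$. This path runs from $(i,1)$ to $(1,j)$ with steps $(-1,0)$ and
$(-1,1)$. Its weight $q^{|\lambda|}$ is $q^i$ times a factor $q^h$ for each rising
step that ends at abscissa~$h$. The total weight of all these paths is
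\[
  M_{ij}=q^{i+\binom j2}\qbinom{i-1}{j-1}.
\]
Condition~\eqref{nest} says that each path runs strictly below the preceding one.
Paths cannot cross without sharing a vertex, so TSPPs correspond to families of
vertex-disjoint paths, and every such family joins its starting points to its end
points in increasing order. In this situation the Lindstr\"om--Gessel--Viennot
lemma~\cite{Lin,GV} states that the families from $\{(i,1):i\in I\}$ to
$\{(1,j):j\in J\}$ have total weight $\det(M_{ij})_{i\in I,j\in J}$. Thus $Z_n$ is the
sum of all minors of $(M_{ij})_{1\le i,j\le n}$, the empty minor included.

\smallskip\noindent\emph{Step 2: a Pfaffian.}
Define a matrix $B$ with rows $i\ge1$ and columns indexed by $\Z$ by
\[
  B_{i,k}=M_{ik},\qquad B_{i,1-k}=(-1)^{k-1}\delta_{i,k}\qquad(k\ge1).
\]
Its first $n$ rows vanish outside the columns $1-n,\dots,n$. Expand a maximal minor
of this $n\times2n$ matrix along its nonpositive columns, from left to right. All
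signs cancel, and each minor of $(M_{ij})_{1\le i,j\le n}$ arises exactly once. So
$Z_n$ is the sum of the maximal minors of the first $n$ rows of~$B$.

Let $Q=(Q_{ij})_{i,j\ge0}$ be the skew-symmetric matrix with
\[
  Q_{0j}=\sum_lB_{jl},\qquad
  Q_{ij}=\sum_{k<l}(B_{ik}B_{jl}-B_{il}B_{jk})\qquad(i,j\ge1).
\]
Okada's formula (\cite{O}; see also \cite{Ste1}) states that, for any matrix $B$,
the sum of the maximal minors of the first $n$ rows is
$\Pf(Q_{ij})_{1\le i,j\le n}$ if $n$ is even and $\Pf(Q_{ij})_{0\le i,j\le n}$ if $n$ is odd.

Let $K$ be whichever of $\{0,\dots,N\}$ and $\{1,\dots,N\}$ has odd size. The
principal sub-Pfaffians of $Q$ on $K\setminus\{N\}$ and on $K\cup\{N+1\}$ are
$Z_{N-1}\ne0$ and $Z_{N+1}$. Put
\[
  u_j=(-1)^{N-j}\,\frac{\Pf Q_{K\setminus\{j\}}}{Z_{N-1}}\quad(j\in K),\qquad
  u_j=0\quad(j\notin K),\qquad
  r_i=\sum_ju_jQ_{ji}\quad(i\ge1).
\]
Then $Z_{N-1}r_i$ is the expansion along the last column of the Pfaffian with
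index list $(K,i)$. Therefore
\begin{equation}\label{null}
  u_N=1,\qquad r_1=\dots=r_N=0,\qquad r_{N+1}=Z_{N+1}/Z_{N-1}.
\end{equation}

\smallskip\noindent\emph{Step 3: a change of variables.}
For $l\in\Z$ put
\[
  y_l=\sum_{j\ge1}u_jB_{jl},\qquad
  t_l=\frac12\Bigl(u_0+\sum_{k\le l}y_k-\sum_{k>l}y_k\Bigr).
\]
By these definitions,
\begin{equation}\label{cut}
  y_l=t_l-t_{l-1},\qquad r_i=\sum_lB_{il}(t_{l-1}+t_l).
\end{equation}
Let $s_0=0$ and $s_k=(-1)^{k-1}t_{1-k}$ for $k\ge1$. The first equation
in~\eqref{cut}, with $l=1-k$, gives $u_k=s_k+s_{k+1}$ for $k\ge1$. Hence the
polynomial
\[
  P=s_1+\sum_{a=1}^Nu_a\nu_a
\]
satisfies $CP=(1+S)s$ and $\nabla^NP=1$.

The first Pascal rule gives $M_{il}+M_{i,l+1}=q^{i+\binom l2}\qbinom il$ for
$l\ge0$, where $M_{i0}=0$. So the second equation in~\eqref{cut} becomes
\begin{equation}\label{rw}
  q^{-i}r_i=(Ds)_i+w_i,\qquad\text{where}\quad
  w_i=\sum_{l\ge0}q^{\binom l2}\qbinom il t_l.
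\end{equation}
This also holds for $i=0$ if we set $r_0=0$, because $s_1=t_0$. For $i\ge0$, the
second Pascal rule and the $q$-Vandermonde sum give
\begin{align*}
  w_{i+1}-(1+q^i)w_i
  &=q^i\sum_{l\ge0}q^{\binom l2}\qbinom il y_{l+1}
   =\sum_{a\ge1}u_aq^{a+i}\sum_{l\ge0}q^{l^2}\qbinom il\qbinom{a-1}l\\
  &=\sum_{a\ge1}u_aq^{a+i}\qbinom{a-1+i}i
   =q^{i+1}(\nabla P)(q^{i+1})=P(q^{i+1})-P(q^i).
\end{align*}
Now $e_i=P(q^i)+s_i+(Ds)_i$ and $s_{i+1}-s_i=-q^i(Ds)_i$. Together
with~\eqref{rw} this yields
\[
  e_{i+1}-e_i=q^{-i-1}r_{i+1}-(1+q^i)q^{-i}r_i\qquad(i\ge0).
\]
Since $e_0=P(1)-s_1=0$, the lemma follows from~\eqref{null}.
\end{proof}

For example, $N=1$ gives $P=\frac{1-q}2+\nu_1$ and
$s=(0,\frac{1-q}2,\frac{1+q}2,-\frac{1+q}2,\dots)$. Then $e_0=e_1=0$ and
$q^2e_2=1+q+q^2+q^3+q^4=Z_2$.

\section{Thrinacia}\label{sec:tri}

We now set plane partitions aside and study a second relation between values and
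Newton coefficients. Let $\omega$ be a primitive cube root of unity, and put
\[
  \Delta=qS^2V-\omega C,\qquad\text{that is,}\qquad
  (\Delta f)_b=qf(q^{b+2})-\omega(\nabla^bf)(1).
\]
The equations $(\Delta f)_b=0$ are solved by a formula of Rodrigues type. For
$n\ge0$ let
\[
  W_n(x)=(q^{n+1}x)_n\,(q^{-n-1}x)_n,\qquad
  F_n(x)=(q^nx+\omega+\omega^2q^{n+1})\,W_n(x),\qquad
  \chi_n=\frac{\nabla^{n+1}F_n}{\nabla^{2n+1}F_n}.
\]
As $F_n$ has degree $2n+1$, the denominator is a nonzero constant. Thus $\chi_n$
has degree $n$, and $\nabla^n\chi_n=1$.

\begin{lem}\label{lem:chi}
We have
\begin{align}
  (\Delta\chi_n)_b&=0\qquad(0\le b<n),\label{chi1}\\
  (\Delta\chi_n)_n&=\frac{-\omega H_n}{1-\omega q^{n+1}},
  \qquad\text{where}\quad
  H_n=\frac{(q)_{3n+3}\,(q)_n}{(q)_{2n+1}\,(q)_{2n+2}},\label{chi2}
\end{align}
and, for $n\ge1$,
\begin{equation}\label{chi3}
  \theta_n:=(\nabla^{n-1}\chi_n)(0)
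  =\frac1{1-q^{2n+1}}
   \Bigl(q(1+q^{2n+2})\frac{1-q^n}{1-q}-\omega q^{n+1}-\omega^2q^{2n+2}\Bigr).
\end{equation}
\end{lem}

\begin{proof}
\emph{Proof of~\eqref{chi1}.}
Let $n\ge1$, and consider the triangle of integer points $(i,j,k)$ with $i+j+k=-2$
and $i,j,k\ge-n-1$. Call a function $G$ on this triangle \emph{harmonic} if
\begin{equation}\label{harm}
  G(i+1,j,k)=q^j\bigl(G(i,j,k+1)-G(i,j+1,k)\bigr)
\end{equation}
whenever $i+j+k=-3$ and $i,j,k\ge-n-1$. Such a function is determined by its values
on the side $i=-n-1$, where $j$ runs through the $3n+2$ integers from $-n-1$
to~$2n$. By interpolation, the harmonic functions are therefore exactly the
functions
\[
  G_F(i,j,k)=(\nabla^{i+n+1}F)(q^{-j}),\qquad\deg F\le3n+1,
\]
and $G_F$ determines $F$. For $d\in\{n-1,n\}$ we have:
\begin{itemize}
\item[(a)] $G_F$ vanishes for all $i>d$ if and only if $\deg F\le d+n+1$;
\item[(b)] $G_F$ vanishes for all $j>d$ if and only if $F(q^{-j})=0$ for $d<j\le2n$;
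\item[(c)] $G_F$ vanishes for all $k>d$ if and only if $F(q^{-j})=0$ for
  $-n-1\le j<n-1-d$.
\end{itemize}
For (a), the row $i=d+1$ has $2n-d$ points, and $\nabla^{d+n+2}F$ has degree less
than $2n-d$. In (b) and (c), the conditions on $F$ express the vanishing on the
side $i=-n-1$, and \eqref{harm} passes it from each row to the next.

Now define a rotation $\rho$ by
\[
  (\rho G)(i,j,k)=\gamma(i,j)\,G(j,k,i),\qquad
  \gamma(i,j)=(-1)^jq^{1+ij+j(j+5)/2}.
\]
If $i+j+k=-3$, then $\gamma(i+1,j)=q^j\gamma(i,j)$ and
$\gamma(i,j+1)=-q^{-k}\gamma(i,j)$. So \eqref{harm} for $\rho G$ at $(i,j,k)$ is the
same equation as \eqref{harm} for $G$ at $(j,k,i)$, and $\rho$ preserves harmonicity.
Moreover $\rho^3=1$, since for $m=i+j+k=-2$ we have
\[
  \gamma(i,j)\gamma(j,k)\gamma(k,i)=(-1)^mq^{3+m(m+5)/2}=1.
\]

Let $\mathcal H$ be the space of $\Q(q)$-valued harmonic functions that vanish
wherever some coordinate exceeds~$n$. It is stable under $\rho$. By (a)--(c) it
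consists of the functions $G_{\ell W_n}$ with $\deg\ell\le1$, and we identify
$G_{\ell W_n}$ with~$\ell$. Again by (a)--(c), the elements of $\mathcal H$ that also
vanish for $i=n$, for $j=n$, or for $k=n$ form three lines, spanned respectively by
\[
  \ell_1=q^{n+1}-1,\qquad \ell_2=1-q^nx,\qquad \ell_3=q^nx-q^{n+1}.
\]
The rotation maps the first line to the second and the second to the third. Its
minimal polynomial on the plane $\mathcal H$ has degree at most two, divides
$X^3-1$, and is not $X-1$. As $X^2+X+1$ is irreducible over $\Q(q)$, we get
$1+\rho+\rho^2=0$ on~$\mathcal H$. Comparing $\ell_1+\rho\ell_1+\rho^2\ell_1=0$ with
$\ell_1+\ell_2+\ell_3=0$ shows that $\rho\ell_1=\ell_2$ and $\rho\ell_2=\ell_3$.
After we adjoin $\omega$, it follows that
\[
  \omega^2\ell_1-\ell_2=q^nx+\omega+\omega^2q^{n+1}
\]
is an eigenvector with eigenvalue $\omega$. In other words,
$\rho G_{F_n}=\omega G_{F_n}$. For $0\le b<n$ the point $(b,0,-b-2)$ lies in the
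triangle, and there this equation reads
\[
  q\,(\nabla^{n+1}F_n)(q^{b+2})=\omega\,(\nabla^{n+1+b}F_n)(1).
\]
This is~\eqref{chi1}.

\smallskip\noindent\emph{Proof of~\eqref{chi2}.}
Let $n\ge0$. The leading coefficient of $F_n$ is $q^{n^2}$, so
\[
  \kappa:=\nabla^{2n+1}F_n=q^{n^2}\prod_{k=1}^{2n+1}(1-q^{-k})
  =-q^{-n^2-3n-1}(q)_{2n+1}.
\]
In general $x^m\nabla^mf(x)$ is a linear combination of $f(x),f(x/q),\dots,f(x/q^m)$
whose first and last coefficients are $1$ and $(-1)^mq^{\binom m2}$. Since $F_n$
vanishes at $q^2,\dots,q^{n+1}$, we obtain
\[
  q\,(\nabla^{n+1}F_n)(q^{n+2})
  =q^{-n^2-3n-1}\Bigl(F_n(q^{n+2})-(-1)^nq^{\binom{n+1}2}F_n(q)\Bigr).
\]
The two values are
\begin{align*}
  F_n(q)&=\omega(1-q^{n+1})(q^{n+2})_n(q^{-n})_n
         =(-1)^n\omega\,q^{-\binom{n+1}2}(q)_{2n+1},\\
  F_n(q^{n+2})&=\omega\,\frac{1-q^{3n+3}}{1-\omega q^{n+1}}\,(q^{2n+3})_n(q)_n.
\end{align*}
The term with $F_n(q)$ thus contributes $\omega\kappa$. After division by $\kappa$ it
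cancels against $\omega\nabla^n\chi_n=\omega$, leaving
$(\Delta\chi_n)_n=-F_n(q^{n+2})/(q)_{2n+1}$. This is~\eqref{chi2}.

\smallskip\noindent\emph{Proof of~\eqref{chi3}.}
Write $F_n=q^{n^2}(x^{2n+1}-\tau x^{2n}+\cdots)$. Then
$\theta_n=-\tau/(1-q^{-2n-1})$, and $\tau$ is the sum of the zeros of $F_n$, namely
\[
  \tau=(q^{-2n}+q^2)\frac{1-q^n}{1-q}-\omega q^{-n}-\omega^2q.\qedhere
\]
\end{proof}

\section{The Bow}\label{sec:bow}

It remains to connect the two linear systems. Fix $N\ge1$, take $P$, $s$ and $e$ from
Lemma~\ref{lem:P}, and abbreviate $z=q^N$ and $R=Z_{N+1}/Z_{N-1}$. The connection is
made by the operator
\[
  \Phi=(1+\sigma)(q^{-1}\sigma-\omega^2)+\omega(q+q^{-1}\sigma)\nabla.
\]

\subsection*{An identity in two $q$-commuting variables}

The definitions, together with $\sigma=1-x\nabla$, give
\[
  C\nabla=SC,\qquad C\sigma=DC,\qquad SV\sigma=V,\qquad SV\nabla=-q^{-1}DV.
\]
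Consequently $C\Phi=\Psi C$ and $qS^2V\Phi=\Lambda V$, where
\begin{align*}
  \Psi&=(1+D)(q^{-1}D-\omega^2)+\omega(q+q^{-1}D)S,\\
  \Lambda&=(1+S)(1-\omega^2qS)-\omega D(S+q^{-1}).
\end{align*}
We claim that
\begin{equation}\label{key}
  \Lambda\,(1+D)=-\omega\,\Psi\,(1+S).
\end{equation}
Indeed, move $D$ to the left by means of $SD=q^{-1}DS$, and use
$1+\omega+\omega^2=0$:
\begin{align*}
  \Lambda(1+D)
  &=(1+S)(1-\omega^2qS)
   +D\bigl[(1+q^{-1}S)(1-\omega^2S)-\omega(S+q^{-1})\bigr]
   -\omega q^{-1}D^2(1+S)\\
  &=\bigl[\,1-\omega^2qS+D(1-\omega q^{-1}-\omega^2q^{-1}S)
   -\omega q^{-1}D^2\,\bigr](1+S).
\end{align*}
The last bracket is $-\omega\Psi$.

Since $VP=e-(1+D)s$ and $CP=(1+S)s$, identity~\eqref{key} eliminates the unknown
sequence~$s$:
\[
  \Delta\Phi P=\Lambda VP-\omega\Psi CP=\Lambda e.
\]
Now $(\Lambda e)_b$ is a linear combination of $e_b,e_{b+1},e_{b+2}$ in which
$e_{b+2}$ has coefficient $\omega q^{-b}-\omega^2q$. By Lemma~\ref{lem:P},
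\begin{equation}\label{res}
  (\Delta\Phi P)_b=0\quad(0\le b<N-1),\qquad
  (\Delta\Phi P)_{N-1}=\omega z^{-2}(1-\omega z)R.
\end{equation}

\subsection*{Comparing one coefficient}

The polynomial $\Phi P$ has degree at most $N$, so
$\Phi P=c_0\chi_0+\dots+c_N\chi_N$ with constants $c_n$. By \eqref{chi1}
and~\eqref{chi2}, the equations~\eqref{res} form a triangular system for
$c_0,\dots,c_{N-1}$ with nonzero diagonal. Its solution is
\[
  c_n=0\quad(n<N-1),\qquad
  c_{N-1}=-\frac{(1-\omega z)^2}{z^2}\,\frac R{H_{N-1}}.
\]
Moving $\nabla^k$ past $\Phi$ replaces $\sigma$ by $q^{-k}\sigma$. With $k=N$ we find
\[
  c_N=\nabla^N\Phi P=(1+z^{-1})(q^{-1}z^{-1}-\omega^2)
  =\frac{(1+z)(1-\omega^2qz)}{qz^2}.
\]
Next apply $\nabla^{N-1}$ to $\Phi P=c_N\chi_N+c_{N-1}\chi_{N-1}$ and put $x=0$, where
$\sigma$ has no effect. With $\theta=(\nabla^{N-1}P)(0)$, the result is
\begin{equation}\label{last}
  (1+qz^{-1})(z^{-1}-\omega^2)\,\theta+\omega(q+z^{-1})
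  =c_N\theta_N-\frac{(1-\omega z)^2}{z^2}\,\frac R{H_{N-1}}.
\end{equation}

The two unknowns $\theta$ and $R$ lie in $\Q(q)$, whereas \eqref{last} is an equation
in the quadratic extension $\Q(q,\omega)$. It therefore amounts to two equations. To
eliminate $\theta$, let $\mu\colon\Q(q,\omega)\to\Q(q)$ be the $\Q(q)$-linear map with
\[
  \mu(1)=z,\qquad\mu(\omega)=-1-z,\qquad\text{and hence}\qquad\mu(\omega^2)=1.
\]
Then $\mu(z^{-1}-\omega^2)=0$ and $\mu\bigl((1-\omega z)^2\bigr)=3z(1+z)$. Put
$\beta=q(1+q^2z^2)(1-z)/(1-q)$. By~\eqref{chi3},
\[
  (1-qz^2)(1-\omega^2qz)\,\theta_N
  =\beta(1-\omega^2qz)-\omega qz(1-q^2z^2)+q^2z^2(1-\omega^2),
\]
and $\mu$ maps the right-hand side to
\[
  qz\bigl[(1+q^2z^2)(1-z)+(1+z)(1-q^2z^2)-qz(1-z)\bigr]
  =qz\,(2-qz+qz^2-2q^2z^3).
\]
Applying $\mu$ to~\eqref{last} and dividing by $(1+z)/z$ now gives
\[
  \frac{3R}{H_{N-1}}=1+qz+\frac{2-qz+qz^2-2q^2z^3}{1-qz^2}
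  =\frac{3(1-q^2z^3)}{1-qz^2}.
\]
We have proved that
\begin{equation}\label{ratio}
  \frac{Z_{N+1}}{Z_{N-1}}
  =\frac{(1-q^{3N+2})\,(q)_{3N}\,(q)_{N-1}}{(q)_{2N-1}\,(q)_{2N+1}}
  \qquad(N\ge1).
\end{equation}

\subsection*{The product}

Let $\Pi_n$ be the product in Theorem~\ref{main}. Its factors with $k=n$ telescope
in $j$, so
\[
  \frac{\Pi_n}{\Pi_{n-1}}=\prod_{i=1}^n\frac{1-q^{2n+i-1}}{1-q^{n+2i-2}}.
\]
Multiply the cases $n=N$ and $n=N+1$. The exponents in the denominator are then
$N,N+1,\dots,3N-1$ and $3N+1$, whence
\[
  \frac{\Pi_{N+1}}{\Pi_{N-1}}
  =\frac{(q)_{3N-1}}{(q)_{2N-1}}\cdot\frac{(q)_{3N+2}}{(q)_{2N+1}}
   \cdot\frac{(q)_{N-1}}{(q)_{3N-1}(1-q^{3N+1})}.
\]
This is the right-hand side of~\eqref{ratio}. Since $Z_0=\Pi_0=1$ and
$Z_1=\Pi_1=1+q$, Theorem~\ref{main} follows by induction. \qed

\section{Epilogue}

Two determinant evaluations come with the proof. Okada showed that the determinant
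treated in~\cite{KKZ}, which is Conjecture~46 of~\cite{Kra1}, equals $Z_n^2$. Its
evaluation thus follows from Theorem~\ref{main}. Secondly, writing $\Delta$ in the
basis $\nu_0,\nu_1,\dots$ and using Lemma~\ref{lem:chi} gives
\[
  \det_{0\le a,b<n}\Bigl(q^{a+1}\qbinom{a+b+1}a-\omega\,\delta_{a,b}\Bigr)
  =\prod_{k=0}^{n-1}\frac{-\omega H_k}{1-\omega q^{k+1}}.
\]
At $q=1$ this is the case $m=1$ of a determinant of Ciucu, Eisenk\"olbl,
Krattenthaler and Zare~\cite[Theorem~13]{CEKZ}, which is a weighted count of
cyclically symmetric lozenge tilings of a hexagon with a triangular hole.

The authors of~\cite{KKZ} ended by wondering whether the theorem has a short proof
or whether heavy computation is unavoidable. The argument above shows that the
computation can be avoided. It is still algebraic, however, and we do not know a
combinatorial explanation of~\eqref{key}.

\end{document}
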